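\documentclass[a4paper]{scrartcl}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ca}{\widetilde{\angle}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Hess}{Hess}

\title{On spaces and moduli spaces of metrics with lower sectional curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a smooth bundle with fiber \(S^2\times S^2\) which has a fiberwise metric of positive Ricci curvature, but no fiberwise metric of non-negative sectional curvature. The inclusion of the space of non-negatively curved metrics on \(S^2\times S^2\) into the space of metrics of non-negative Ricci curvature is therefore not a weak homotopy equivalence.

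We also separate positive from non-negative sectional curvature on a simply connected manifold. The oriented moduli space of positively curved metrics on the quaternionic flag manifold contains an essential loop which can be contracted through non-negatively curved metrics.
\end{abstract}

\section{Introduction}

For a closed manifold \(M\), let \(\cR(M)\) be the space of Riemannian metrics with the \(C^\infty\)-topology. A superscript will denote the subspace defined by a curvature condition. This gives the \(\Diff(M)\)-invariant subspaces
\begin{equation}\label{eq:chain}
\begin{array}{ccccc}
\cR^{\sec>0}(M)&\subset&\cR^{\Ric>0}(M)&\subset&\cR^{\scal>0}(M)\\
\cap&&\cap&&\cap\\
\cR^{\sec\geq0}(M)&\subset&\cR^{\Ric\geq0}(M)&\subset&\cR^{\scal\geq0}(M).
\end{array}
\end{equation}
As in \cite{Wie}, \(\Diff_0(M)\) is the group of orientation-preserving diffeomorphisms. The quotients by this group are the \emph{oriented moduli spaces} \(\cM_0^{\sec>0}(M)\), \(\cM_0^{\sec\geq0}(M)\), and so on.

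A basic problem is to decide whether these curvature conditions differ topologically on simply connected manifolds. By work of Gromov \cite{Gr} and Sha--Yang \cite{SY}, the first column of \eqref{eq:chain} can be empty while the second is not. Here we consider the problem for families of metrics. \emph{If a simply connected manifold does admit metrics of positive or non-negative sectional curvature, does the topology of the space, or moduli space, of these metrics see more than the weaker curvature conditions?}

On \(S^2\) and \(S^3\) the three spaces in the first row are all contractible, see \cite{BK} and the references there. In higher dimensions many non-trivial classes are known; see \cite{TWr} for background. However, they do not bear on the question. The components found by Kreck and Stolz \cite{KS} and the homotopy classes found in \cite{KKR} and \cite{FR} are detected by index theory, so they remain non-trivial in positive scalar curvature. Hertl's classes in the observer moduli spaces of \(\C P^n\) \cite{He} are detected by the underlying smooth bundles. The method of Tuschmann and Wiemeler \cite{TW} rests on the splitting theorem, which requires an infinite fundamental group and uses only the Ricci curvature.

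We answer the question affirmatively. The first step is an obstruction to non-negative sectional curvature in families.

\begin{theorem}\label{thm:bundle}
For some \(N\) there is a smooth bundle over \(\C P^N\) with fiber \(S^2\times S^2\) which admits a fiberwise metric of positive Ricci curvature, but no fiberwise metric of non-negative sectional curvature.
\end{theorem}

The bundle has structure group \(S^1\), but the fiberwise metrics which we exclude are not assumed to have any symmetry. The same obstruction leads to the following theorem.

\begin{theorem}\label{thm:spaces}
Let \(M=S^2\times S^2\), and let \(\mathcal{C}\subset\mathcal{C}'\) be \(\Diff(M)\)-invariant subspaces of \(\cR(M)\) with \(\mathcal{C}\subset\cR^{\sec\geq0}(M)\) and \(\cR^{\Ric>0}(M)\subset\mathcal{C}'\). Then
\[H_*(\mathcal{C};\Q)\rightarrow H_*(\mathcal{C}';\Q)\]
is not an isomorphism. In particular, no inclusion of a space in the first column of \eqref{eq:chain} into a space in another column is a weak homotopy equivalence.
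\end{theorem}

The space \(\cR^{\sec\geq0}(S^2\times S^2)\) contains the product metric, and \(\cR^{\sec>0}(S^2\times S^2)\) is non-empty according to a recent preprint of Brendle and Hung \cite{BH}. Our proofs do not use that preprint.

Our third theorem compares the two conditions in the first column with each other. Let \(W=Sp(3)/Sp(1)^3\) be the manifold of flags in \(\mathbb{H}^3\). It is simply connected and has dimension twelve.

\begin{theorem}\label{thm:flag}
There is a map \(D^2\rightarrow\cM_0^{\sec\geq0}(W)\) with the following properties.
\begin{enumerate}
\item Every point other than the center is mapped into \(\cM_0^{\sec>0}(W)\). The metric at the center has positive Ricci curvature, and it has positive sectional curvature on a non-empty open set.
\item The boundary loop is non-zero in \(H_1(\cM_0^{\sec>0}(W);\Z/3)\).
\end{enumerate}
In particular, \(\cM_0^{\sec>0}(W)\rightarrow\cM_0^{\sec\geq0}(W)\) is not injective on fundamental groups.
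\end{theorem}

Thus a family in the moduli space whose members are non-negatively curved, and positively curved at some point, cannot always be deformed into positive curvature relative to its boundary. For the analogous question about single manifolds see \cite{Wk02}.

We are not aware of earlier results which separate these curvature conditions on a simply connected manifold that admits the stronger one. Two limitations should be noted. The proof of Theorem~\ref{thm:spaces} does not identify a degree in which the homology groups differ. And the loop in Theorem~\ref{thm:flag} becomes contractible if one also divides by orientation-reversing diffeomorphisms.

The idea behind the proofs is taken from Wiemeler's work on positive scalar curvature \cite{Wie}. It is to obtain topological information from the stabilizers of the action of the diffeomorphism group on metrics. There, classes descend to the moduli space because no isometry group can kill them, and loops are detected by the action of diffeomorphisms on cohomology. We apply this idea to symmetries which are permitted by one curvature condition and forbidden by another.

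For Theorem~\ref{thm:flag} the forbidden symmetry permutes three cohomology classes cyclically. For Theorems~\ref{thm:bundle} and \ref{thm:spaces} it is a circle action. There it is not enough that the circle has no fixed point in \(\cR^{\sec\geq0}(M)\), since a circle can act freely on a contractible space. We show that every compact invariant set of non-negatively curved metrics maps equivariantly to a representation sphere without fixed points whose dimension is \emph{independent of the set}. To do so we combine a Borsuk--Ulam argument with the angle count which Hsiang and Kleiner \cite{HK} introduced for isometric actions; see Grove and Wilking \cite{GW} for isometric actions in non-negative curvature. The invariant metric of positive Ricci curvature comes from a twisted version of the surgeries of Sha--Yang \cite{SY} and Anderson \cite{An}.

In Section~\ref{sec:balanced} we introduce a weak substitute for invariance of a metric. In Section~\ref{sec:topo} we combine it with comparison geometry and prove the obstruction. The circle action is constructed in Section~\ref{sec:action}, and isometries of \(W\) are studied in Section~\ref{sec:flag}. Section~\ref{sec:proofs} completes the proofs of the three theorems.

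\section{Balanced metrics}\label{sec:balanced}

Let \(\C_n\) be the representation of \(S^1\) of weight \(n\). If \(S^1\) acts on \(M\), \(p\) is a fixed point and \(\cL\) is an equivariant complex line bundle, we write \(\mu_p(\cL)\in\Z\) for the weight of \(\cL_p\).

\begin{definition}
Let \(0<\epsilon<1\). A smooth circle action on a closed simply connected four-manifold \(M\) is \(\epsilon\)-admissible if it has exactly four fixed points \(p_1,\dots,p_4\), and there are integers \(b_1=b_2\) and \(b_3=b_4\), prime to \(3\) and at least \(2\pi/\epsilon\), such that:
\begin{itemize}
\item[(A1)] \(T_{p_i}M\cong\C_3\oplus\C_{b_i}\) as real representations.
\item[(A2)] Every equivariant line bundle satisfies \(\mu_{p_1}\equiv\mu_{p_2}\) mod \(3b_1\) and \(\mu_{p_3}\equiv\mu_{p_4}\) mod \(3b_3\).
\item[(A3)] Some equivariant line bundle has the weights \(1,1,0,0\) at \(p_1,\dots,p_4\).
\end{itemize}
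\end{definition}

We fix such an action in this section and the next. The circle acts on \(\cR(M)\) by push-forward, so that \(\lambda\in S^1\) is an isometry from \((M,g)\) to \((M,\lambda g)\).

Fix isomorphisms as in (A1). A metric \(g\) is given at \(p_i\) by a positive symmetric endomorphism \(P_g\) of the Euclidean space \(\C^2\). We use \(P_g^{1/2}\) to identify \((T_{p_i}M,g)\) isometrically with \(\C^2\). This identification is continuous in \(g\), and it is equivariant because \(P_{\lambda g}=\lambda P_g\lambda^{-1}\).

For \(x\neq y\) let \(U(x,y)\) be the compact set of unit initial vectors of minimal geodesics from \(x\) to \(y\). We regard \(U_{ij}(g)=U(p_i,p_j)\) as a subset of \(S^3\subset\C^2\). Then \(U_{ij}(\lambda g)=\lambda U_{ij}(g)\). Since limits of minimal geodesics are minimal, the set of pairs \((g,u)\) with \(u\in U_{ij}(g)\) is closed.

Define \(\phi:S^3\rightarrow[0,\pi/2]\) by \(\cos\phi(z_1,z_2)=|z_1|\), and let \(T(t)=\phi^{-1}(t)\). The distance from \(u\in S^3\) to \(T(t)\) is \(|\phi(u)-t|\). We call \(T(0)\) and \(T(\pi/2)\) the \emph{coordinate circles}. We say that \(A\) \emph{lies within \(\eta\) of} \(B\) if \(A\) is contained in the closed \(\eta\)-neighborhood of \(B\).

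\begin{definition}
A metric \(g\) is balanced if for all \(i\neq j\) there is a \(\phi_{ij}\in[0,\pi/2]\) such that \(T(\phi_{ij})\) lies within \(\epsilon\) of \(U_{ij}(g)\).
\end{definition}

Invariance of a metric is a condition of infinite codimension. In contrast, being balanced can be enforced by finitely many equations.

\begin{lemma}\label{lem:balanced}
There is a finite dimensional complex representation \(V_0\) with \(V_0^{S^1}=0\) which has the following property. For every compact invariant \(K\subset\cR(M)\), the set of balanced metrics in \(K\) is the zero set of a continuous equivariant map \(K\rightarrow V_0\).
\end{lemma}
\begin{proof}
Fix \(i\neq j\), and let \(S^1\) act on \(S^3\) with weights \(3\) and \(b_i\). Each \(T(t)\) lies within \(\pi/b_i\leq\epsilon/2\) of any orbit contained in it. Indeed, one can first match the second coordinate, and then adjust the first by a \(b_i\)-th root of unity.

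Let \(\Phi_n:S^3\rightarrow V_n\) be the equivariant map whose components are the monomials in \(z_1,\bar z_1,z_2,\bar z_2\) of degree at most \(n\) and of non-zero weight. Then \(V_n^{S^1}=0\). We claim that for some \(n\) the following holds: if \(U\subset S^3\) is compact and the convex hull of \(\Phi_n(U)\) contains \(0\), then some \(T(t)\) lies within \(\epsilon\) of \(U\).

Otherwise there are counterexamples \(U_n\) for all \(n\), and probability measures \(\nu_n\) on \(U_n\) with \(\int\Phi_n\,d\nu_n=0\). A subsequence converges weakly to a probability measure \(\nu\) which annihilates all monomials of non-zero weight. So \(\nu\) is invariant, and its support contains an orbit. Every open ball centered on this orbit meets \(U_n\) for all large \(n\) in the subsequence. Hence the orbit lies within \(\epsilon/2\) of some \(U_n\). This is a contradiction, and the claim follows.

Let \(Z_{ij}\) be the set of those \(g\in K\) for which some \(T(t)\) lies within \(\epsilon\) of \(U_{ij}(g)\). It is closed and invariant. For \(g\in K-Z_{ij}\), the claim shows that the convex set
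\[\{v\in V_n:\ \operatorname{Re}\langle v,\Phi_n(u)\rangle>0\text{ for all }u\in U_{ij}(g)\}\]
is non-empty. A vector which belongs to it for one \(g\) does so for all nearby \(g\). Using a partition of unity and averaging over \(S^1\), we can therefore choose an element \(v(g)\) continuously and equivariantly. It is never zero. Multiply \(v/|v|\) by a continuous invariant function on \(K\) with zero set \(Z_{ij}\). This gives an equivariant map \(K\rightarrow V_n\) with zero set \(Z_{ij}\). Finally, take the direct sum over all pairs \((i,j)\).
\end{proof}

\section{Consequences of Toponogov's theorem}\label{sec:topo}

In this section \(g\) is a balanced metric with \(\sec\geq0\). We put \(\delta=40\epsilon\) and assume that \(\epsilon\) is smaller than a universal constant. The constants implicit in \(O(\delta)\) are universal as well.

We write \(|xy|\) for the distance, and \(\ca(x,p,y)\) for the angle at \(p\) in the Euclidean triangle with side lengths \(|px|,|py|,|xy|\). We use Toponogov's theorem in two forms, see \cite[Chapter 2]{CE}.
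\begin{itemize}
\item[(T1)] If \(u\in U(p,y)\) and \(v\in T_pM\) is arbitrary, then the distance from \(y\) to \(\exp_p(v)\) is at most \(\bigl\||py|u-v\bigr\|\). In particular, \(\ca(x,p,y)\leq\angle(u',u)\) for all \(u'\in U(p,x)\).
\item[(T2)] The angle \(\ca(x,p,y)\) does not decrease when \(x\) or \(y\) moves towards \(p\) on a minimal geodesic.
\end{itemize}
By (T1), for \(x\neq p_i\), \(u\in U(p_i,x)\) and distinct \(i,j,k\) we have
\begin{align}
\ca(x,p_i,p_j)&\leq|\phi(u)-\phi_{ij}|+\epsilon\leq\pi/2+\epsilon,\label{eq:one}\\
\ca(p_k,p_i,p_j)&\leq|\phi_{ik}-\phi_{ij}|+2\epsilon.\label{eq:two}
\end{align}
The second inequality has the following consequence.
\begin{itemize}
\item[(R)] If \(\ca(p_k,p_i,p_j)\geq\pi/2-\eta\), then one coordinate circle lies within \(\eta+3\epsilon\) of \(U_{ij}\), and the other lies within \(\eta+3\epsilon\) of \(U_{ik}\).
\end{itemize}

\begin{lemma}\label{lem:angles}
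\begin{enumerate}
\item For each \(i\) we have \(\min_j\phi_{ij}\leq12\epsilon\) and \(\max_j\phi_{ij}\geq\pi/2-12\epsilon\).
\item There are distinct fixed points \(p,p',q\) such that \(|pp'|\) is the smallest distance between two fixed points and \(\ca(p',p,q)\geq\pi/2-\delta\).
\end{enumerate}
\end{lemma}
\begin{proof}
Put \(s_i=\max_j\phi_{ij}-\min_j\phi_{ij}\leq\pi/2\). The four fixed points span four comparison triangles. Adding \eqref{eq:two} over their twelve angles gives
\[4\pi\leq 2(s_1+s_2+s_3+s_4)+24\epsilon\leq4\pi+24\epsilon.\]
Hence \(s_i\geq\pi/2-12\epsilon\), which proves the first claim. Moreover, the two sides of \eqref{eq:two} always differ by at most \(24\epsilon\).

Now let \(p_i,p_j\) be a closest pair. If \(\phi_{ij}\) is the largest or the smallest of the three values at \(p_i\), take \(k\) at the other extreme. Then \(\ca(p_j,p_i,p_k)\geq s_i-22\epsilon\geq\pi/2-\delta\).

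Otherwise \eqref{eq:two} gives a \(k\) with \(\ca(p_j,p_i,p_k)\leq\pi/4+2\epsilon\). In this triangle the angle at \(p_k\) is the smallest one, because it is opposite to a shortest side. So the angle at \(p_j\) is at least \(\pi/2-4\epsilon\), and we take \(p=p_j\), \(p'=p_i\), \(q=p_k\).
\end{proof}

Recall from \cite{GS} that \(x\neq q\) is \emph{critical} for \(q\) if every non-zero vector in \(T_xM\) makes an angle of at most \(\pi/2\) with some element of \(U(x,q)\). In this case (T1) gives \(|qy|^2\leq|qx|^2+|xy|^2\) for all \(y\). Estimating \(|xy|^2\) by (T1) at \(q\), we obtain
\begin{equation}\label{eq:crit}
|qy|\cos\angle(u,u')\leq|qx|\qquad\text{for all }u\in U(q,x),\ u'\in U(q,y).
\end{equation}
Let \(L_i\) be the distance from \(p_i\) to the nearest other fixed point.

\begin{lemma}\label{lem:ball}
The closed ball \(\bar B(p_i,L_i/2)\) has a contraction to \(p_i\) which does not increase the distance to \(p_i\). On a compact invariant set of balanced metrics with \(\sec\geq0\), these contractions can be chosen continuously and equivariantly.
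\end{lemma}
\begin{proof}
By Lemma~\ref{lem:angles}, every unit vector at \(p_i\) makes an angle of at most \(\pi/4+\epsilon<\pi/3\) with an element of some \(U_{ij}\). So by \eqref{eq:crit} the ball contains no critical point.

Hence, for \(x\neq p_i\) in the ball, the vectors \(X\in T_xM\) with \(g(X,v)>0\) for all \(v\in U(x,p_i)\) form a non-empty convex set. This condition is open in \((g,x,X)\). A partition of unity and averaging give smooth vector fields \(X_g\) which satisfy it, depend continuously and equivariantly on \(g\), and agree with the gradient of \(-|p_ix|^2\) near \(p_i\). The distance to \(p_i\) decreases along their flows, at a rate which is bounded below outside any neighborhood of \(p_i\). So the flows converge uniformly to \(p_i\).
\end{proof}

Choose \(p,p',q\) as in Lemma~\ref{lem:angles}, and put \(m=|pp'|\) and \(\ell=|pq|\). By (R) we can name the coordinate circles at \(p\) so that
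\begin{equation}\label{eq:type}
C\text{ lies within }2\delta\text{ of }U(p,p'),\qquad C^\perp\text{ lies within }2\delta\text{ of }U(p,q).
\end{equation}
We have no control over the ratios of the distances between the fixed points. The next lemma takes care of this.

\begin{lemma}\label{lem:loops}
Every loop in \(\bar B(q,2\delta\ell)\) is null-homotopic in \(\Omega=B(q,\ell/2)\).
\end{lemma}
\begin{proof}
Let \(o\neq q\) be a fixed point nearest to \(q\), and put \(L=|qo|\). If \(L\geq4\delta\ell\), the claim follows from Lemma~\ref{lem:ball}. So assume \(L<4\delta\ell\).

Since \(m\leq L\), both \(p\) and \(p'\) have distance at least \(\ell-2L>L\) from \(q\) and from \(o\). Thus \(o\) is the fourth fixed point, and \(\bar B(o,L/2)\subset\Omega\) is contractible by Lemma~\ref{lem:ball}.

In the comparison triangle of \(p,q,o\) the angle at \(p\) is \(O(\delta)\), and the angle at \(o\) is at most \(\pi/2+\epsilon\) by \eqref{eq:one}. Hence \(\ca(p,q,o)\geq\pi/2-O(\delta)\). By (R), a coordinate circle \(C_q\) lies within \(O(\delta)\) of \(U(q,o)\), and the other coordinate circle \(C_q^\perp\) lies within \(O(\delta)\) of \(U(q,p)\).

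Suppose that the lemma is false. A loop in \(\bar B(q,2\delta\ell)\) is homotopic to a product of loops at \(q\) of length at most \(5\delta\ell\). So there is a shortest loop \(\gamma\) at \(q\) which is essential in \(\Omega\), and its length \(2r\) is at most \(5\delta\ell\). It is a geodesic loop. Both of its halves are minimal, since otherwise \(\gamma\) would be a product of two shorter loops. Thus its midpoint \(x\) is critical for \(q\). Let \(u_0,u_1\in U(q,x)\) be the initial vectors of the two halves.

By \eqref{eq:crit} with \(y=p\), both \(u_0\) and \(u_1\) make an angle of at least \(\pi/2-O(\delta)\) with every element of \(U(q,p)\), and hence with every element of \(C_q^\perp\). So they lie within \(O(\delta)\) of \(C_q\), and hence of \(U(q,o)\). Now \eqref{eq:crit} with \(y=o\) gives \(r\geq(1-O(\delta))L\). On the other hand, \(\ca(x,q,o)=O(\delta)\), and either \(x=o\) or \(\ca(x,o,q)\leq\pi/2+\epsilon\). This gives \(r\leq(1+O(\delta))L\).

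Join \(u_0\) to \(u_1\) by a path \(u_t\) which stays within \(O(\delta)\) of \(C_q\). By (T1), the loop \(t\mapsto\exp_q(ru_t)\) stays within \(O(\delta)L\) of \(o\). So it is null-homotopic in \(\bar B(o,L/2)\). But the map \((s,t)\mapsto\exp_q(su_t)\), \(0\leq s\leq r\), shows that it is freely homotopic to \(\gamma\) or its inverse in \(\Omega\). This is a contradiction.
\end{proof}

By (T1) and \eqref{eq:type}, the point \(\exp_p(mu)\) lies in \(\bar B(p',2\delta m)\) for every \(u\in C\). Follow the geodesic from \(p\) to this point, and then the contraction of Lemma~\ref{lem:ball} to \(p'\). This defines a map
\begin{equation}\label{eq:sphere}
C\times[0,1]\rightarrow M
\end{equation}
which sends the two ends to \(p\) and \(p'\). We regard it as a map \(S_g:S^2\rightarrow M\).

\begin{lemma}\label{lem:primitive}
There is a class in \(H^2(M;\Z)\) which takes the value \(1\) on \([S_g]\).
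\end{lemma}
\begin{proof}
Let \(D\) be the disc parametrized by \(y=\exp_p(tu^\perp)\), where \(u^\perp\in C^\perp\) and \(0\leq t\leq\ell\). Let \(x=\exp_p(su)\), where \(u\in C\) and \(0\leq s\leq m\). By (T1) and \eqref{eq:type}, there are points \(x_0\) and \(y_0\) on minimal geodesics from \(p\) to \(p'\) and to \(q\), respectively, with
\[|px_0|=s,\qquad|py_0|=t,\qquad|xx_0|\leq2\delta s,\qquad|yy_0|\leq2\delta t.\]
If \(s,t>0\), then \(\ca(x_0,p,y_0)\geq\pi/2-\delta\) by (T2). Therefore, in all cases,
\[|xy|\geq(\cos\delta-4\delta)\max(s,t)\geq\tfrac{9}{10}\max(s,t).\]
The remaining part of \(S_g\) lies within \(4\delta m\) of \(\exp_p(mu)\). Hence the parametrized surfaces \(S_g\) and \(D\) meet only for \(s=t=0\), where they are transverse.

Since \(\partial D\subset\bar B(q,2\delta\ell)\) and \(m\leq\ell\), the same estimate shows that \(S_g\) misses \(\Omega\). By Lemma~\ref{lem:loops} we can close up \(D\) with a disc in \(\Omega\). The resulting sphere has intersection number \(\pm1\) with \(S_g\). Its Poincar\'e dual, with a suitable sign, is the required class.
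\end{proof}

We can now prove the obstruction.

\begin{theorem}\label{thm:obstruction}
There is an \(\epsilon>0\) with the following property. For every \(\epsilon\)-admissible action on a manifold \(M\), there is an \(N\) such that every compact invariant \(K\subset\cR^{\sec\geq0}(M)\) has a continuous equivariant map to \(V-\{0\}\), for some complex representation \(V\) with \(\dim_\C V=N\) and \(V^{S^1}=0\).
\end{theorem}
\begin{proof}
Let \(Z\subset K\) be the set of balanced metrics. There are \(48\) choices of a tuple \(\tau=(p,p',q,C)\). Let \(Z_\tau\) be the set of those \(g\in Z\) for which \(\tau\) satisfies \eqref{eq:type} and the second assertion of Lemma~\ref{lem:angles}. The sets \(Z_\tau\) are compact and invariant, and they cover \(Z\). We claim that each \(Z_\tau\) maps equivariantly to the unit circle in \(\C_n\) for some \(n\neq0\).

The class \([S_g]\in H_2(M;\Z)\) is locally constant on \(Z_\tau\). So \(Z_\tau\) is a finite disjoint union of closed invariant sets on which it is constant. It suffices to prove the claim for each such set \(Z'\), since the weights can then be made equal by taking powers.

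We choose an equivariant line bundle \(\cL\) as follows. If \(\{p,p'\}\) is \(\{p_1,p_2\}\) or \(\{p_3,p_4\}\), we let \(c_1(\cL)\) be the class from Lemma~\ref{lem:primitive}. The action lifts to this bundle because \(H^1(M;\Z)=0\), see \cite{HY}. Otherwise we take the bundle from (A3). Put \(\mu=\mu_{p'}(\cL)-\mu_p(\cL)\), and let \(w,w^\perp\geq3\) be the weights of \(C,C^\perp\).

The maps \eqref{eq:sphere} combine to a continuous equivariant map \(Z'\times C\times[0,1]\rightarrow M\). The restrictions of the pull-back of \(\cL\) to the two ends are equivariantly isomorphic. A unitary isomorphism is a map \(F:Z'\times C\rightarrow S^1\) with
\[F(\lambda g,\lambda^wu)=\lambda^\mu F(g,u).\]
Here we identify \(C\) with \(S^1\). Since \(F(g,\cdot)\) is a clutching function for \(S_g^*\cL\), its degree is \(k=\pm\langle c_1(\cL),[S_g]\rangle\). So \(u\mapsto F(g,u)u^{-k}\) has a continuous logarithm, which is unique up to a constant in \(2\pi i\Z\). Hence
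\[G(g)=\exp\int_C\log\bigl(F(g,u)u^{-k}\bigr)\,du\]
is well defined and continuous, where \(du\) is the Haar measure of total mass one. It satisfies \(G(\lambda g)=\lambda^nG(g)\) with \(n=\mu-kw\).

For the first choice of \(\cL\) we have \(k=\pm1\), and \(ww^\perp\) divides \(\mu\) by (A2). For the second we have \(\mu=\pm1\). In both cases \(n\neq0\), which proves the claim.

By Tietze's theorem and averaging, the map on \(Z_\tau\) extends to an equivariant map \(K\rightarrow\C_n\). These \(48\) maps and the map from Lemma~\ref{lem:balanced} have no common zero. So we can take \(N=\dim_\C V_0+48\).
\end{proof}

\section{An admissible action with positive Ricci curvature}\label{sec:action}

We will obtain the action by surgery on two exceptional orbits of a circle action on \(S^3\times S^1\). First we construct the pieces which are glued in. Let \(\vartheta\) and \(\varphi\) be the polar and the azimuthal angle on \(S^2\). For \(\theta,l>0\), let \(B(\theta,l)\) be the quotient of \(S^2\times\R\) by \((\vartheta,\varphi,\tau)\mapsto(\vartheta,\varphi+2\pi\theta,\tau+l)\).

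\begin{lemma}\label{lem:cap}
There is a \(\theta_0>0\) with the following property. Let \(0<\theta<\theta_0\) and \(0<\rho<\pi/2\). Then, for every sufficiently small \(l>0\), there is a metric of positive Ricci curvature on \(D^2\times S^2\) such that:
\begin{enumerate}
\item The boundary is \(B(\theta,l)\) with the metric \(\sin^2\!\rho\;g_{S^2}+d\tau^2\).
\item The second fundamental form with respect to the outward normal is greater than \(\sin\rho\cos\rho\;g_{S^2}\), that is, the difference is positive definite.
\item The translation of the boundary by \(\tau\) extends to an isometry, which rotates \(D^2\) through \(2\pi\tau/l\) and \(S^2\) through \(-2\pi\theta\tau/l\).
\end{enumerate}
\end{lemma}
\begin{proof}
We use the Riemannian Kerr metrics of mass one, see \cite{GH}:
\[
g_\alpha=\Sigma\Bigl(\frac{dr^2}{Q}+d\vartheta^2\Bigr)+\frac{Q}{\Sigma}\bigl(d\tau+\alpha\sin^2\!\vartheta\,d\varphi\bigr)^2+\frac{\sin^2\vartheta}{\Sigma}\bigl((r^2-\alpha^2)d\varphi-\alpha\,d\tau\bigr)^2.
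\]
Here \(\Sigma=r^2-\alpha^2\cos^2\vartheta\), \(Q=r^2-2r-\alpha^2\) and \(r\geq r_+=1+\sqrt{1+\alpha^2}\). The level sets of \(r\) are taken to be \(B(\theta,\beta)\), where
\[\theta=\alpha/\sqrt{1+\alpha^2},\qquad\beta=4\pi r_+/\sqrt{1+\alpha^2}.\]
Then the \(g_\alpha\) form a smooth family of complete Ricci-flat metrics on \(\R^2\times S^2\). Polar coordinates on \(\R^2\) are \(\sqrt{r-r_+}\) and \(2\pi\tau/\beta\), and the azimuthal angle on the factor \(S^2\) is \(\varphi-2\pi\theta\tau/\beta\). For \(\alpha=0\) we get
\[g_0=(1-2/r)^{-1}dr^2+(1-2/r)\,d\tau^2+r^2g_{S^2}.\]
For large \(r\) this expression also defines a metric on the end of the Kerr manifold. With respect to the flat metric \(dr^2+r^2g_{S^2}+d\tau^2\), the formula for \(g_\alpha\) gives
\begin{equation}\label{eq:decay}
|\nabla^j(g_\alpha-g_0)|=O(r^{-2-j}),\qquad j=0,1,2,
\end{equation}
uniformly for \(|\alpha|\leq1\).

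For a metric \(g\) put \(H(g)=2\Hess(r^2)+\Delta(r^2)\,g\), where \(\Delta\) is the trace of the Hessian. For \(g_0\) the eigenvalues of \(\Hess(r^2)\) are \(2-2/r\), \(2/r\), and twice \(2-4/r\). So \(H(g_0)\geq2g_0\). By \eqref{eq:decay}, and by continuity on compact sets, \(H(g_\alpha)\geq g_\alpha\) for all small \(\alpha\). This determines \(\theta_0\).

Let \(R\) be large. Using a cut-off function of \(r/R\), interpolate between \(g_\alpha\) on \(\{r\leq R/4\}\) and \(g_0\) on \(\{r\geq R/2\}\). By \eqref{eq:decay}, the resulting metric \(g'\) satisfies \(|\Ric_{g'}|=O(R^{-4})\) and \(H(g')\geq g'\). On \(\{r\leq R\}\cong D^2\times S^2\) put \(g''=e^{-2\kappa r^2}g'\), where \(\kappa=R^{-7/2}\). The formula for a conformal change gives
\[\Ric_{g''}=\Ric_{g'}+\kappa H(g')+O(\kappa^2R^2)\geq\bigl(R^{-7/2}-O(R^{-4})\bigr)g'>0.\]

Near the boundary we have \(g''=dt^2+h^2d\tau^2+f^2g_{S^2}\), with \(h=e^{-\kappa r^2}\sqrt{1-2/r}\) and \(f=re^{-\kappa r^2}\). At \(r=R\) and for large \(R\),
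\[\frac{d\log h}{dr}=\frac{1}{R(R-2)}-2\kappa R>0,\qquad\frac{df}{dt}=\sqrt{1-2/R}\,(1-2\kappa R^2)>\cos\rho.\]
Rescale \(g''\) so that \(f=\sin\rho\) on the boundary, and then rescale \(\tau\) so that \(h=1\) there. The three assertions now hold with \(l=\beta R^{-1}\sqrt{1-2/R}\,\sin\rho\). As \(R\) varies, \(l\) takes all sufficiently small positive values.
\end{proof}

We also need Perelman's gluing theorem \cite{Pe}; a detailed proof is given in \cite{BWW}. Suppose that compact manifolds of positive Ricci curvature are glued along an isometry of their boundaries, and that the sum of the outward second fundamental forms is positive definite. Then the metric can be smoothed near the boundary to one of positive Ricci curvature.

The proof produces a \(C^2\)-metric by polynomial interpolation in the normal coordinate, so it preserves an isometric circle action. An invariant \(C^2\)-metric can be \(C^2\)-approximated by smooth invariant metrics. Hence the theorem holds equivariantly.

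\begin{theorem}\label{thm:action}
For every \(0<\epsilon<1\) there is an \(\epsilon\)-admissible action on \(S^2\times S^2\) which preserves a metric of positive Ricci curvature.
\end{theorem}
\begin{proof}
Choose distinct primes \(b,d>\max(3,2\pi/\epsilon,3/\theta_0)\), and integers \(k_1,k_2\) with \(k_1d\equiv3\) mod \(b\) and \(k_2b\equiv3\) mod \(d\). Let \(X\cong S^3\times S^1\) be the quotient of \(S^3\times\R\) by
\[(z_1,z_2,s)\mapsto(e^{2\pi ik_1/b}z_1,e^{2\pi ik_2/d}z_2,s+1),\]
with the metric \(g_{S^3}+\eta^2ds^2\), where \(\eta>0\). The circle \(\R/bd\Z\) acts isometrically on \(X\) by translations in \(s\), and it has no fixed points. Its subgroups of order \(b\) and \(d\) fix the tori \(\{z_1=0\}\) and \(\{z_2=0\}\), respectively.

Choose an orbit in each of these tori, and remove the open \(\rho\)-tubes around the two orbits. Here \(\rho\) is independent of \(\eta\), and so small that the closed tubes are embedded and miss \(Y=\{|z_1|=|z_2|\}\). Call the complement \(X_0\). With \(\tau=\eta s\), its boundary components are \(B(3/b,\eta d)\) and \(B(3/d,\eta b)\). They have the metric \(\sin^2\!\rho\;g_{S^2}+d\tau^2\) and the outward second fundamental form \(-\sin\rho\cos\rho\;g_{S^2}\). For small \(\eta\) we can therefore glue in two pieces from Lemma~\ref{lem:cap}. This gives a closed \(S^1\)-manifold \(M\).

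The Ricci curvature of \(X_0\) is non-negative, and its kernel is spanned by the parallel field \(\partial_s\). Let \(\psi\) solve \(\Delta\psi=-1\) on \(X_0\) with zero boundary values. By uniqueness it is invariant, so \(\Hess\psi(\partial_s,\partial_s)=0\). Multiply the metric of \(X_0\) by \(e^{2\sigma\psi}\). The derivative at \(\sigma=0\) of the Ricci curvature in the direction of \(\partial_s\) is \(-\Delta\psi=1\). So for small \(\sigma>0\) the Ricci curvature is positive. The boundary metric is unchanged, and the sums of the second fundamental forms remain positive definite. By the gluing theorem, \(M\) has an invariant metric of positive Ricci curvature.

Next we check (A1)--(A3). On the first copy of \(D^2\times S^2\) the circle acts with weights \(b\) and \(-3\). So this copy contains two fixed points \(p_1,p_2\) as in (A1). They are joined by \(\{0\}\times S^2\), which is fixed by \(\Z/3\). They are also joined by the sphere which consists of the annulus \(X_0\cap\{z_1=0\}\) and two discs, and this sphere is fixed by \(\Z/b\). The character by which a subgroup acts on the fibers of an equivariant line bundle is constant on each component of its fixed point set. This gives (A2) for \(p_1,p_2\). The same argument applies to the fixed points \(p_3,p_4\) in the second copy.

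Choose integers \(n_1,n_2\) with \(n_1k_1d+n_2k_2b\equiv-1\) mod \(bd\). Then \(z_1^{n_1}z_2^{n_2}e^{2\pi is/(bd)}\) is a well-defined nowhere vanishing function of weight one on \(Y\). The hypersurface \(Y\) separates \(p_1,p_2\) from \(p_3,p_4\). We use this function to glue the product bundle with fiber \(\C_1\) on one side to the product bundle with fiber \(\C_0\) on the other side. This gives (A3).

It remains to identify \(M\). It bounds the manifold obtained from \(D^4\times S^1\) by attaching two \(2\)-handles along curves which represent \(d\) and \(b\) in \(\pi_1(X)=\Z\). Homotopic circles in a four-manifold are isotopic. So, after handle slides following the Euclidean algorithm, one of the \(2\)-handles cancels the \(1\)-handle. Thus \(M\) is an \(S^2\)-bundle over \(S^2\).

Let \(\cL\) be a line bundle on \(M\), and lift the action to it. Let \(e_i\) be the product of the tangential weights at \(p_i\), with the sign given by the orientation. The localization formula gives
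\[\sum_i\mu_{p_i}(\cL)/e_i=0,\qquad\sum_i\mu_{p_i}(\cL)^2/e_i=\langle c_1(\cL)^2,[M]\rangle.\]
Since all \(e_i\) are odd, subtracting these equations shows that the intersection form is even. Hence \(M\cong S^2\times S^2\).
\end{proof}

\section{Isometries of the quaternionic flag manifold}\label{sec:flag}

A point of \(W\) is an ordered triple of orthogonal lines in \(\mathbb{H}^3\). The three tautological line bundles give classes \(x_1,x_2,x_3\) of degree four, and \(H^*(W;\Z)\) is the quotient of \(\Z[x_1,x_2,x_3]\) by the symmetric polynomials of positive degree. It has rank \(1,2,2,1\) in the degrees \(0,4,8,12\). A basis of \(H^8\) is \(x_1^2,x_2^2\), and permutations of the \(x_i\) act on \(H^{12}\) by their sign.

We normalize the generator of \(H^4(\mathbb{H}P^\infty)\) so that it pulls back to the square of a generator of \(H^2(\C P^\infty)\). Then the mod \(3\) Steenrod operation satisfies \(P^1x_i=2x_i^2\). In particular,
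\begin{equation}\label{eq:steenrod}
P^1:H^4(W;\Z/3)\rightarrow H^8(W;\Z/3)\quad\text{is an isomorphism.}
\end{equation}

\begin{lemma}\label{lem:aut}
Every \(f\in\Diff_0(W)\) permutes \(x_1,x_2,x_3\) by an even permutation. This defines a continuous homomorphism \(\Pi:\Diff_0(W)\rightarrow\Z/3\).
\end{lemma}
\begin{proof}
We have \((sx_1+tx_2)^3=3st(s-t)x_1^2x_2\). So the \(\pm x_i\) are the only primitive classes of degree four whose cube vanishes. Among them, only the \(x_i\) satisfy \(P^1x=2x^2\). Hence \(f^*\) permutes the \(x_i\). The permutation is even because \(f\) preserves the orientation.
\end{proof}

\begin{lemma}\label{lem:smith}
Let \(f\in\Diff_0(W)\) have order three, with \(\Pi(f)\neq0\). Then the fixed point set of \(f\) has no orientable six-dimensional component \(F\) with \(b_3(F)\geq2\).
\end{lemma}
\begin{proof}
Suppose that \(F\) exists. Let \(G=\langle f\rangle\), take coefficients in \(\Z/3\), and let \(t\) generate \(H^2(BG)\). Consider the spectral sequence
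\[E_2^{i,j}=H^i(G;H^j(W))\Longrightarrow H_G^{i+j}(W).\]
The modules \(H^4(W)\) and \(H^8(W)\) are two-dimensional and non-trivial. So \(E_2^{i,j}\) is one-dimensional for \(j=0,4,8,12\) and all \(i\geq0\), and it vanishes otherwise.

For \(n>12\) the restriction \(H^n_G(W)\rightarrow H^n(BG\times W^G)\) is an isomorphism \cite[Chapter VII]{Br}. The left-hand side has dimension at most four, and the right-hand side has dimension at least four. It follows that \(W^G=F\), that \(H^*(F)\) is concentrated in the degrees \(0,3,6\), and that \(E_2=E_\infty\) in total degree greater than \(12\).

Let \(u\in H_G^{15}(W)\) represent a non-zero element of \(E_\infty^{11,4}\). Restriction to \(F\) preserves the filtration. So, after subtracting a class pulled back from \(BG\), we may assume that \(u\) restricts to \(t^6\otimes y\) with \(y\in H^3(F)\). Now \(P^1(t^6)=6t^8=0\) and \(P^1y\in H^7(F)=0\). Therefore \(P^1u=0\).

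On the other hand, \(P^1\) is a stable operation. Hence it preserves the filtration by the skeleta of \(BG\), and it acts on the \(E_1\)-term through its action on \(H^*(W)\). By \eqref{eq:steenrod}, \(P^1u\) represents a non-zero element of \(E_2^{11,8}=E_\infty^{11,8}\). This is a contradiction.
\end{proof}

We need two results about a closed positively curved \(n\)-manifold. By Weinstein's theorem \cite{We}, if it is oriented and \(n\) is even, then every orientation-preserving isometry has a fixed point. By Wilking's connectedness theorem \cite[Theorem 2.1]{Wk03}, the inclusion of a closed totally geodesic submanifold of codimension \(k\) is \((n-2k+1)\)-connected.

\begin{theorem}\label{thm:isometries}
Every orientation-preserving isometry of a positively curved metric on \(W\) lies in the kernel of \(\Pi\).
\end{theorem}
\begin{proof}
First consider a closed connected orientable totally geodesic submanifold \(F\subset W\). If \(\dim F=10\), the inclusion is \(9\)-connected. Then \(b_2(F)=0\) and \(b_8(F)=2\), which contradicts Poincar\'e duality. If \(\dim F=8\), the inclusion is \(5\)-connected. Then all odd Betti numbers of \(F\) vanish.

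Now let \(f\) be an orientation-preserving isometry with \(\Pi(f)\neq0\). The closure of \(\langle f\rangle\) is a compact abelian Lie group, and each of its components contains an element of finite order. Passing to a power of such an element, we may assume that \(f\) has order \(3^k\).

The fixed point set \(W^f\) is non-empty by Weinstein's theorem. Its Euler characteristic is the Lefschetz number of \(f\), which is \(1-1-1+1=0\). Since \(f\) has odd order, the components of \(W^f\) are orientable and even-dimensional. They are totally geodesic, and hence simply connected by Synge's theorem. So the components of dimension \(0,2,4\) or \(8\) have positive Euler characteristic. Therefore there is a six-dimensional component \(F\) with \(b_3(F)\geq2\). Lemma~\ref{lem:smith} shows that \(k\geq2\).

Then \(h=f^{3^{k-1}}\) has order three and acts trivially on cohomology. The Euler characteristic of \(W^h\) is six, and its total Betti number is at most six by Smith theory \cite[Chapter III]{Br}. So its odd Betti numbers vanish. The component \(F'\) of \(W^h\) which contains \(F\) is therefore different from \(F\), and it must have dimension eight. But then \(F\subset F'\) is \(5\)-connected, and \(b_3(F)=b_3(F')=0\). This is a contradiction.
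\end{proof}

\section{The proofs of Theorems \ref{thm:bundle}, \ref{thm:spaces} and \ref{thm:flag}}\label{sec:proofs}

\begin{proof}[Proof of Theorems \ref{thm:bundle} and \ref{thm:spaces}]
Take \(\epsilon\) from Theorem~\ref{thm:obstruction}, an \(\epsilon\)-admissible action on \(M=S^2\times S^2\) from Theorem~\ref{thm:action}, and the corresponding number \(N\). For an \(S^1\)-space \(A\), write \(A_N=S^{2N+1}\times_{S^1}A\). Let \(t\in H^2(A_N;\Q)\) be the pull-back of the generator of \(H^2(\C P^N;\Z)\).

Let \(K\subset\cR^{\sec\geq0}(M)\) be compact and invariant. By Theorem~\ref{thm:obstruction}, the vector bundle over \(K_N\) associated to \(V\) has a nowhere vanishing section. Its Euler class is \(t^N\) times the product of the weights of \(V\), and this product is non-zero. So \(t^N=0\) on \(K_N\). Every singular cycle in \(\cR^{\sec\geq0}(M)_N\) is contained in such a \(K_N\). Hence
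\begin{equation}\label{eq:nilpotent}
t^N=0\quad\text{in }H^{2N}(\cR^{\sec\geq0}(M)_N;\Q).
\end{equation}

The invariant metric of Theorem~\ref{thm:action} induces a fiberwise metric of positive Ricci curvature on the bundle \(M_N\rightarrow\C P^N\). A fiberwise metric with \(\sec\geq0\) would be a section of \(\cR^{\sec\geq0}(M)_N\rightarrow\C P^N\). By \eqref{eq:nilpotent} there is no such section. This proves Theorem~\ref{thm:bundle}.

Suppose that \(\mathcal{C}\rightarrow\mathcal{C}'\) is a rational homology equivalence. By the Serre spectral sequence, so is \(\mathcal{C}_N\rightarrow\mathcal{C}'_N\). The class \(t^N\) vanishes on \(\mathcal{C}_N\) by \eqref{eq:nilpotent}. But it does not vanish on \(\mathcal{C}'_N\), because the invariant metric gives a section of \(\mathcal{C}'_N\rightarrow\C P^N\). This contradiction proves Theorem~\ref{thm:spaces}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flag}]
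The isotropy representation of \(W\) splits as \(\mathfrak{m}=\mathfrak{m}_1\oplus\mathfrak{m}_2\oplus\mathfrak{m}_3\). Scaling a bi-invariant inner product by \(s_i>0\) on \(\mathfrak{m}_i\) gives a homogeneous metric \(g_s\). The normal homogeneous metric \(g_{(1,1,1)}\) has \(\sec\geq0\) and \(\Ric>0\). Valiev \cite{Va} determined the positively curved metrics in this family; see also \cite[Section 5]{BM}. We only need the following part of this result. If \(D\) is a sufficiently small round disc about \((1,1,1)\) in the plane \(s_1+s_2+s_3=3\), then \(g_s\) has positive sectional curvature for all \(s\in D\) other than the center.

Let \(c:W\rightarrow W\) permute the three lines cyclically. It commutes with \(Sp(3)\), and \(\Pi(c)\neq0\). Pull-back by \(c\) permutes the \(s_i\) cyclically, so it rotates \(D\) through \(2\pi/3\).

Let \(g_s'\) be the Cheeger deformation \cite{Ch} of \(g_s\), with a fixed parameter, along the subgroup \(Sp(2)\times Sp(1)\) of \(Sp(3)\). A Cheeger deformation preserves \(\sec\geq0\), and up to a linear automorphism of each tangent space it creates no new flat planes. So \(g'_s\) has \(\sec>0\) away from the center of \(D\), and it has \(\sec\geq0\) and \(\Ric>0\) at the center.

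The metric at the center is positively curved at the base point of \(W\), by the following standard argument, compare \cite{Ta}. The Lie algebra of the subgroup is \(\mathfrak{k}=\mathfrak{sp}(1)^3\oplus\mathfrak{m}_3\), with complement \(\mathfrak{p}=\mathfrak{m}_1\oplus\mathfrak{m}_2\cong\mathbb{H}^2\). A flat plane at the base point would give linearly independent \(X,Y\in\mathfrak{m}\) with \([X,Y]=0\) and \([X_{\mathfrak{k}},Y_{\mathfrak{k}}]=0\). Since \(S^4\) has rank one, we may assume that \(Y_{\mathfrak{k}}=0\). Then \([X_{\mathfrak{p}},Y]=[X,Y]_{\mathfrak{k}}=0\). Since \(\mathbb{H}P^2\) has rank one, we may also assume that \(X_{\mathfrak{p}}=0\). But a non-zero element of \(\mathfrak{m}_3\) acts invertibly on \(\mathfrak{p}\), so \([X,Y]\neq0\).

The family \(g_s'\) is still equivariant with respect to \(c\). Hence it induces a map from the disc \(D/\langle c\rangle\) to \(\cM_0^{\sec\geq0}(W)\), and this map has the first property in the theorem.

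The action of \(\Diff(W)\) on \(\cR(W)\) is proper \cite{Eb}, so \(\cR^{\sec>0}(W)/\ker\Pi\) is a Hausdorff space. By Theorem~\ref{thm:isometries}, the group \(\Diff_0(W)/\ker\Pi\cong\Z/3\) acts freely on it. Therefore
\[\cR^{\sec>0}(W)/\ker\Pi\rightarrow\cM_0^{\sec>0}(W)\]
is a principal \(\Z/3\)-bundle. The boundary loop of our disc lifts to a path from some \([g'_s]\) to \([c^*g'_s]\). Since \(\Pi(c)\neq0\), the class in \(H^1(\cM_0^{\sec>0}(W);\Z/3)\) which classifies this bundle is non-zero on the loop. This is the second property.
\end{proof}

\end{document}
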